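\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\He}{\mathbb H}
\newcommand{\G}{\mathbb G}
\newcommand{\B}{\mathbb B}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\CH}{\mathcal C^1_H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Whitney Theorem for Maps between Carnot Groups]{Pliable Homomorphisms and the Whitney Extension Theorem for Maps between Carnot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Juillet and Sigalotti, the Whitney extension theorem holds for $\C^1$ horizontal curves in a Carnot group exactly when the group is pliable. We remove the restriction to curves: an ordered pair $(\G_1,\G_2)$ of Carnot groups has the $\CH$ extension property if and only if every homogeneous homomorphism from $\G_1$ to $\G_2$ is pliable, in a sense defined here.

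We then settle the case of maps from Euclidean spaces to Heisenberg groups. The pair $(\R^k,\He_n)$ has the extension property if and only if $k\le n$. No assumption is made on the rank of the prescribed derivatives. The same range is sharp for the Lusin approximation of Lipschitz maps. Finally, for curves in an arbitrary Carnot group, we show that Lusin approximation is equivalent to pliability.
\end{abstract}

\maketitle

\section{Introduction}

Whitney's theorem \cite{Whi} says that values and first derivatives prescribed on a closed subset of $\R^k$ come from a $\C^1$ map as soon as they obey Taylor's formula. The statement makes sense for maps between Carnot groups, with Pansu derivatives in place of linear maps. A pair $(\G_1,\G_2)$ for which it is true is said to have the \emph{$\CH$ extension property}. All pairs $(\G_1,\R^d)$ have it \cite{FSS,VP}; see \cite{DM,DIZ} for recent work on scalar functions. When the target is not Abelian, the extension has to solve a nonlinear system of differential equations, and the answer depends on the groups.

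For curves, Zimmerman \cite{Zim} proved the property for the Heisenberg groups $\He_n$. Juillet and Sigalotti \cite{JS} proved that $(\R,\G)$ has it if and only if $\G$ is \emph{pliable}: the endpoints of the $\C^1$-small horizontal perturbations of any horizontal segment fill a neighborhood of its endpoint. Their result has been carried to sub-Riemannian manifolds \cite{SS} and localized to sets of directions \cite{SZ1}. Pliability has been compared with other openness conditions \cite{JSS} and studied under quotients \cite{SZ3}. Extensions of higher order are known for curves in the Heisenberg group and in free groups of step $2$ \cite{PSZ,Shi}.

For domains of higher dimension and non-Abelian targets, the results on the $\CH$ extension property that we know of are negative. In \cite{JS} it is explained why the property should fail for $(\R^{n+1},\He_n)$, and a counterexample of Kozhevnikov involving ultrarigid groups is given. The Lipschitz problem is better understood: $(\R^k,\He_n)$ has the Lipschitz extension property exactly when $k\le n$, by the work of Wenger and Young \cite{WY} and of Balogh and F\"assler \cite{BF}.

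Our first theorem extends the characterization of \cite{JS} to all pairs. We call a homogeneous homomorphism $L$ \emph{pliable} if maps that are $\C^1$-close to $L$ near a compact set can be continued from that set while staying $\C^1$-close to $L$ (Definition~\ref{d:pliable}). For $L(t)=\exp(tX)$ this is the pliability of the vector $X$ (Remark~\ref{r:curves}).

\begin{theo}\label{t:general}
A pair $(\G_1,\G_2)$ of Carnot groups has the $\CH$ extension property if and only if every homogeneous homomorphism from $\G_1$ to $\G_2$ is pliable.
\end{theo}

Beyond curves, this condition is no longer a question of control theory, and the real difficulty is to decide it. Our main result does so for Heisenberg targets in the whole range of dimensions. We say that $(\G_1,\G_2)$ has the \emph{Lusin property} if every Lipschitz map from a subset of $\G_1$ of finite Haar measure into $\G_2$ agrees with $\CH$ maps outside sets of arbitrarily small measure.

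\begin{theo}\label{t:main}
For $k,n\ge1$ the following are equivalent:
\begin{enumerate}
\item[(i)] $k\le n$;
\item[(ii)] $(\R^k,\He_n)$ has the $\CH$ extension property;
\item[(iii)] $(\R^k,\He_n)$ has the Lusin property.
\end{enumerate}
\end{theo}

The case $k=1$ is due to Zimmerman \cite{Zim} and, for (iii), to Speight \cite{Spe}. For $k\ge2$ the admissible derivatives form a singular cone, and the prescribed derivative may change rank on an arbitrary closed set. Most of the proof is spent on these changes of rank.

Lusin approximation of curves holds in groups of step $2$ \cite{LS} and more generally in pliable groups \cite{JS}. It fails in the Engel group \cite{Spe}, and in the model filiform groups and free groups of step at least $3$ \cite{SZ2,SZ3}. We show that it fails in every group that is not pliable.

\begin{theo}\label{t:lusin}
A Carnot group $\G$ is pliable if and only if every horizontal curve $\gamma:[a,b]\to\G$ agrees with $\CH$ curves outside sets of arbitrarily small measure.
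\end{theo}

Several ideas below come from elsewhere. The proof of necessity in Theorem~\ref{t:general} follows the plan of \cite{JS}. Working skeleton by skeleton on a Whitney decomposition is the method of the Lipschitz theory \cite{WY}. Definition~\ref{d:pliable} and Lemma~\ref{l:freeze} are forms of Gromov's microflexibility \cite{Gro}. Lemma~\ref{l:frames} is a variant of the connectivity theorems for complexes of isotropic frames \cite{Cha}, proved by the usual removal of bad simplices (see \cite{GRW}). We also use theorems of Paw{\l}ucki \cite{Paw} and of Fernando and Ghiloni \cite{FG}. We do not obtain an algebraic test for the pliability of a general homomorphism.

Section~\ref{s:2} fixes the setting. Sections~\ref{s:3} and~\ref{s:4} prove the two halves of Theorem~\ref{t:general}. Section~\ref{s:5} treats Lusin approximation and contains the implications (ii)$\Rightarrow$(iii)$\Rightarrow$(i) of Theorem~\ref{t:main}. The implication (i)$\Rightarrow$(ii) occupies Section~\ref{s:6}.

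\section{Whitney fields in Carnot groups}\label{s:2}

The first layer of each Carnot group carries a Euclidean norm. We write $d$ for the Carnot--Carath\'eodory distance, $B(x,r)$ for its open balls, $0$ for the identity and $\delta_\lambda$ for the dilations. A homogeneous homomorphism $L:\G_1\to\G_2$ is a group morphism commuting with dilations. It is determined by the linear map that it induces between the first layers, and $|\cdot|$ is the operator norm of such maps.

A map $f$ from an open set $U\subset\G_1$ to $\G_2$ is of class $\CH$ if there are homogeneous homomorphisms $Df_p$, depending continuously on $p\in U$, such that
$$d\big(f(x),f(p)\cdot Df_p(p^{-1}x)\big)=o(d(p,x))\quad\text{as }x\to p.$$
Such a map sends a horizontal curve $\gamma$ to a horizontal curve with velocity $Df_\gamma(\dot\gamma)$ \cite{Mag2}. Apply this to a geodesic rescaled to unit length. Since a curve depends continuously on its velocity, we get the mean value inequality
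\begin{equation}\label{e:mv}
d\big(f(y),f(x)\cdot L(x^{-1}y)\big)\le\Psi(\eta)\,d(x,y),
\end{equation}
valid whenever $|Df-L|\le\eta$ on $B(x,2d(x,y))\subset U$. Here $\Psi(0^+)=0$, and $\Psi$ depends only on the groups and on a bound for $|L|$.

\begin{defi}[\cite{JS,VP}]
Let $K\subset\G_1$ be closed, let $f:K\to\G_2$, and let $L(p)$ be a homogeneous homomorphism depending continuously on $p\in K$. Set
$$T_p(x)=f(p)\cdot L(p)(p^{-1}x).$$
We call $(f,L)$ a \emph{Whitney field} if $d(f(q),T_p(q))=o(d(p,q))$ as $d(p,q)\to0$, uniformly on compact subsets of $K$. The pair $(\G_1,\G_2)$ has the \emph{$\CH$ extension property} if every Whitney field is the restriction of $(F,DF)$ for some $F\in\CH(\G_1,\G_2)$.
\end{defi}

By \eqref{e:mv}, every such restriction is a Whitney field.

\begin{lem}\label{l:compact}
If all Whitney fields on compact sets extend, then all Whitney fields extend.
\end{lem}
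\begin{proof}
Let $\bar B_j$ be the closed ball of center $0$ and radius $j$. Suppose that $F_j$ extends the field from $K\cap\bar B_{j+1}$. Prescribe $(F_j,DF_j)$ on $\bar B_j$ and $(f,L)$ on $K\cap\bar B_{j+2}$. For two points at distance less than $1$, the data either both come from $F_j$ or both come from $(f,L)$. So this is a Whitney field, and we let $F_{j+1}$ extend it. The maps $F_j$ are eventually constant in $j$ on each ball, and their limit is the required extension.
\end{proof}

Fix now a Whitney field on a nonempty compact set $K$, and put
$$\Omega=\G_1\setminus K,\qquad\ell(x)=\dist(x,K).$$
It is enough to extend $(\delta_\lambda\circ f,\delta_\lambda\circ L)$ for one $\lambda>0$. We replace the field by this one, with $\lambda$ small and to be chosen; in particular $|L|\le1$. A \emph{gauge} is a nondecreasing function $\beta:(0,\infty)\to(0,\infty)$, depending on $\lambda$, such that $\beta(0^+)=0$ for each small $\lambda$ and $\sup\beta\to0$ as $\lambda\to0$. The letter $\beta$ denotes a gauge which may be enlarged finitely many times in a proof.

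\begin{lem}\label{l:field}
\textup{(a)} For every $C$ there is a gauge $\beta$ such that, if $p,q\in K$ and $d(p,x),d(q,x)\le Cs$, then
$$s^{-1}d(T_p(x),T_q(x))+|L(p)-L(q)|\le\beta(s).$$

\textup{(b)} Let $F\in\CH(\Omega,\G_2)$. Suppose that to each $x\in\Omega$ corresponds $p\in K$ with $d(x,p)\le C\ell(x)$ and
$$\ell(x)^{-1}d(F(x),T_p(x))+|DF_x-L(p)|\to0\quad\text{as }\ell(x)\to0.$$
Then $F$, completed by $f$ on $K$, is a $\CH$ extension of the field.
\end{lem}
\begin{proof}
We have $T_p(x)=T_p(q)\cdot L(p)(q^{-1}x)$ and $T_q(x)=f(q)\cdot L(q)(q^{-1}x)$. Translate by $f(q)^{-1}$, dilate by $1/s$ and use uniform continuity on bounded sets. This shows that the quantity in (a) is bounded and tends to $0$ with $s$. It is also proportional to $\lambda$, which proves (a). For (b), let $x\to q\in K$ with $x\in\Omega$. By (a), $d(F(x),T_q(x))=o(d(x,q))$ and $DF_x\to L(q)$. For $x\in K$ the same holds by definition.
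\end{proof}

We realize $\He_n$ as $\R^{2n}\times\R$ with the product
$$(w,z)\cdot(w',z')=\big(w+w',z+z'+\tfrac12\omega(w,w')\big),$$
where $\omega((X,Y),(X',Y'))=X\cdot Y'-Y\cdot X'$. Let $\pi(w,z)=w$ and let $\alpha=dz-\frac12\omega(w,dw)$ be the left-invariant contact form. A map $F$ from an open subset of $\R^k$ to $\He_n$ is of class $\CH$ exactly when it is $\C^1$ and \emph{horizontal}, that is, $F^*\alpha=0$. Then $DF$ is identified with $d(\pi F)$. The homogeneous homomorphisms are the maps $x\mapsto(ax,0)$ with $a$ linear and $a^*\omega=0$.

\section{Pliable homomorphisms, necessary condition for extension}\label{s:3}

Let $\B=B(0,1)\subset\G_1$. For $f\in\CH(U,\G_2)$ put
$$[f,L]_U=\sup_{x\in U}\big(d(f(x),L(x))+|Df_x-L|\big).$$

\begin{defi}\label{d:pliable}
A homogeneous homomorphism $L:\G_1\to\G_2$ is \emph{pliable} if, for all $A\subset U\subset\B$ with $A$ compact and $U$ open, and for all $\eps>0$, there is $\eta>0$ with the following property. Every $f\in\CH(U,\G_2)$ with $[f,L]_U<\eta$ agrees on $A$ with some $F\in\CH(\B,\G_2)$ such that $[F,L]_\B<\eps$.
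\end{defi}

\begin{remark}\label{r:curves}
Let $\G_1=\R$ and $L(t)=\exp(tX)$. In \cite{JS}, $X$ is called pliable if the curves that are $\C^1$-close to $L$ on $[0,1]$ and have its initial point and velocity attain all final points and velocities near $(\exp X,X)$. By dilation, the length of the interval is irrelevant.

If $L$ is pliable, so is $X$: let $A$ consist of two intervals, with $f=L$ near the first and $f$ a nearby straight curve near the second. Conversely, let $X$ be pliable. Enlarge $A$ to a finite union of intervals in $U$. On the first half of each gap, interpolate the velocity linearly to $X$. On the second half, use the pliability of $X$ to reach the required point and velocity. Outside the convex hull of $A$, continue with constant velocity. Hence $L$ is pliable.
\end{remark}

\begin{theo}\label{t:necessary}
If $(\G_1,\G_2)$ has the $\CH$ extension property, then every homogeneous homomorphism $L:\G_1\to\G_2$ is pliable.
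\end{theo}
\begin{proof}
Suppose not. There are $A\ne\emptyset$, $U$, $\eps$ and maps $f_j$ with $\eta_j=[f_j,L]_U\to0$, none of which can be continued as in Definition~\ref{d:pliable}. Choose $q_j\in\G_1$ with $d(0,q_j)=2^{-j}$, and let $r_j=2^{-j}/10$ and $K_j=q_j\cdot\delta_{r_j}A$. On the compact set $K=\{0\}\cup\bigcup_jK_j$ define $(f,\Lambda)$ by $f(0)=0$, $\Lambda(0)=L$ and
$$f(q_j\cdot\delta_{r_j}u)=L(q_j)\cdot\delta_{r_j}f_j(u),\qquad\Lambda(q_j\cdot\delta_{r_j}u)=(Df_j)_u\qquad(u\in A).$$
Then $\Lambda$ is continuous. For $x\in K_j$ we have $f(x)=L(x)\cdot a_x$ with $d(0,a_x)\le\eta_jr_j$.

We check the Whitney condition along a sequence of pairs $x\ne y$ with $d(x,y)\to0$. Pairs in a fixed $K_j$ are covered by \eqref{e:mv}, so assume that $x,y\to0$. Fix $c\in(0,1)$ such that the $2c$-neighborhood of $A$ lies in $U$. If $x,y\in K_j$ and $d(x,y)\le cr_j$, apply \eqref{e:mv} to $f_j$ with $\eta=2\eta_j$. In all other cases $d(0,a_x)$ and $d(0,a_y)$ are $o(d(x,y))$, because $K_j$ is at distance at least $r_j$ from the rest of $K$. Since $\Lambda(x)\to L$, dilating by $1/d(x,y)$ gives
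$$d\big(f(y),f(x)\cdot\Lambda(x)(x^{-1}y)\big)=d\big(L(x^{-1}y)\cdot a_y,\;a_x\cdot\Lambda(x)(x^{-1}y)\big)=o(d(x,y)).$$

Let $F$ extend this field, and set $F_j(u)=\delta_{1/r_j}\big(L(q_j)^{-1}\cdot F(q_j\cdot\delta_{r_j}u)\big)$. Then $F_j=f_j$ on $A$, and $DF_j\to L$ uniformly on bounded sets. By \eqref{e:mv}, based at a point of $A$, we get $[F_j,L]_\B\to0$. This is a contradiction.
\end{proof}

\section{Sufficient condition for extension}\label{s:4}

As for curves, pliability of all homomorphisms is automatically uniform.

\begin{lem}\label{l:uniform}
Suppose that every homogeneous homomorphism from $\G_1$ to $\G_2$ is pliable. Given $s,\eps>0$, a single $\eta$ works in Definition~\ref{d:pliable} for all $L$ with $|L|\le1$ and all $A\subset U\subset\B$ such that $U$ contains the $s$-neighborhood of $A$.
\end{lem}
\begin{proof}
Otherwise take counterexamples $(L_j,A_j,U_j,f_j)$ with $[f_j,L_j]_{U_j}\to0$. We may assume that $L_j\to L$ and that $A_j\to A$ in the Hausdorff distance. Apply the pliability of $L$ to the closed $s/4$-neighborhood and the open $s/2$-neighborhood of $A$, with $\eps/2$. This gives a contradiction for large $j$.
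\end{proof}

\begin{theo}\label{t:sufficient}
If every homogeneous homomorphism from $\G_1$ to $\G_2$ is pliable, then $(\G_1,\G_2)$ has the $\CH$ extension property.
\end{theo}
\begin{proof}
By Lemma~\ref{l:compact} we may take $K$ compact. Choose a maximal family of points $x_i\in\Omega$ with $d(x_i,x_j)\ge\min(r_i,r_j)$ for $i\ne j$, where $r_i=\ell(x_i)/100$. The balls $B_i=B(x_i,r_i)$ form a locally finite cover of $\Omega$. If $10B_i$ meets $10B_j$, then $r_i\le2r_j$. By the doubling property, the indices split into $N=N(\G_1)$ classes, in each of which the balls $10B_i$ are disjoint.

Let $p_i\in K$ be nearest to $x_i$. For a $\CH$ map $F$ defined on an open subset of $\Omega$, let $e_i(F)$ be the supremum of
$$(10r_i)^{-1}d(F(x),T_{p_i}(x))+|DF_x-L(p_i)|$$
over the points of $10B_i$ where $F$ is defined. After the translations and dilations that turn $10B_i$ into $\B$ and $T_{p_i}$ into $L(p_i)$, this is the quantity $[F,L(p_i)]$.

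For $0\le c\le N$ put $s_c=2-c/N$, and let $U_c$ be the union of the balls $s_cB_i$ of class at most $c$. We construct $F_c\in\CH(U_c,\G_2)$ with $e_i(F_c)\le\beta(r_i)$ for all $i$. Note that $U_0=\emptyset$.

Given $F_c$, let $U'$ be the union of the balls $s_{c+1}B_j$ of class at most $c$. For $i$ of class $c+1$ let $A_i=\overline{U'}\cap\overline{3B_i}$. The $r_i/(2N)$-neighborhood of $A_i$ lies in $U_c\cap10B_i$. If $\lambda$ is small, Lemma~\ref{l:uniform} gives a $\CH$ map $G_i$ on $10B_i$ with $G_i=F_c$ on $A_i$ and $e_i(G_i)\le\beta(r_i)$, for a larger gauge. (If $A_i$ is empty, take $G_i=T_{p_i}$.) Set $F_{c+1}=F_c$ on $U'$ and $F_{c+1}=G_i$ on $s_{c+1}B_i$. These definitions agree on overlaps. By Lemma~\ref{l:field}(a), the estimate on $e_j(F_{c+1})$ holds for every $j$, again with a larger gauge.

Finally $U_N=\Omega$, and Lemma~\ref{l:field}(b) applies to $F_N$.
\end{proof}

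Theorems~\ref{t:necessary} and~\ref{t:sufficient} prove Theorem~\ref{t:general}.

\section{Application to Lusin approximation}\label{s:5}

\begin{prop}\label{p:lusin}
The $\CH$ extension property implies the Lusin property.
\end{prop}
\begin{proof}
A Lipschitz map $f$ on a measurable set $E\subset\G_1$ is Pansu differentiable at almost every point of $E$, with measurable derivative \cite{Mag1}. If $E$ has finite measure, the theorems of Lusin and Egorov give a compact set $K\subset E$, with $E\setminus K$ as small as we wish, on which $Df$ is continuous and the differentiability is uniform. Then $(f,Df)$ is a Whitney field on $K$, and we extend it.
\end{proof}

The next example proves (iii)$\Rightarrow$(i) in Theorem~\ref{t:main}.

\begin{example}\label{e:sharp}
Let $k>n$. Let $C\subset[0,1]$ be compact, nowhere dense and of positive measure. For $t\in C$ let $\psi(t)=\sum|J|^3$, the sum being over the bounded components $J$ of $\R\setminus C$ to the left of $t$. Then $0<\psi(t')-\psi(t)\le(t'-t)^3$ for $t<t'$ in $C$. The map
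$$f(x,t,x')=\big((x,0),\psi(t)\big)\quad\text{on }[0,1]^n\times C\times[0,1]^{k-n-1}$$
is therefore Lipschitz into $\He_n$.

Suppose that a $\CH$ map $F=((X,Y),z)$ agrees with $f$ on a set $S$ of positive measure. At a density point of $S$ we have $dX=dx$. So $(X,t,x')$ are $\C^1$ coordinates on a neighborhood of that point, which we take to be a box in these coordinates. Along a curve on which $X$ and $x'$ are constant, $F^*\alpha=0$ says that $z-\frac12X\cdot Y$ is constant. By Fubini's theorem one such curve contains two points of $S$, with $t\ne t'$. At both of them $Y=0$, so $\psi(t)=\psi(t')$, which is impossible.
\end{example}

\begin{proof}[Proof of Theorem~\ref{t:lusin}]
Pliability implies the approximation by \cite[Proposition~5.2]{JS}. For the converse, let $X$ be a horizontal vector that is not pliable. We identify a horizontal curve issued from $0$ with its velocity, called a control. Let $R_\eps$ be the set of endpoints of the measurable controls $u$ on $[-1,1]$ with $|u-X|\le\eps$. It is compact, since endpoints are continuous under weak-$*$ convergence of controls.

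\emph{Step 1: for some $\eps>0$, the point $\exp(2X)$ is not interior to $R_\eps$} (compare \cite{JSS}). Let $R'_\eps(T)$ be the set of endpoints of the continuous controls on $[0,T]$ that stay within $\eps$ of $X$ and equal $X$ at both ends. Then $R'_\eps(2)$ is dense in $R_\eps$, and $R'_\eps(2)\cdot R'_\eps(1)\subset R'_\eps(3)$.

In exponential coordinates the endpoint map is a continuous polynomial on $L^2$, and by the theorems of Chow and Sard it is a submersion somewhere. Its restriction to the $L^2$-dense affine space of continuous controls equal to $X$ at both ends is thus a submersion somewhere. Being polynomial, this restriction is a submersion on a set that is dense for the uniform norm. Hence $R'_\eps(1)$ contains nonempty open sets $O$ arbitrarily close to $\exp(X)$.

If $\exp(2X)$ is interior to $R_\eps$, choose such an $O$ with $q\cdot O^{-1}\subset R_\eps$ for all $q$ near $\exp(3X)$. This open set meets $R'_\eps(2)$, so $q\in R'_\eps(3)$. Were this true for every $\eps$, then $X$ would be pliable by \cite[Proposition~3.7]{JS}.

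\emph{Step 2: the curve.} As in \cite{Spe}, we modify a segment in the gaps of a Cantor set. Fix $\eps$ as in Step~1. For every $\eta\in(0,1)$ there is $y$ with $d(0,y)\le2\eta$ and $\exp(X)\cdot y\cdot\exp(X)\notin R_\eps$. This point is the endpoint of a control on $[-1,1]$ that is bounded by $|X|+1$ and equals $X$ outside $[-\eta,\eta]$.

Choose inductively numbers $\eta_j$ and such controls $u_j$, with the $\eta_j$ decreasing so fast that $\sum\eta_j<1$ and the following holds. Every control bounded by $|X|+1$ that differs from $u_j$ on a set of measure at most $2\sum_{i>j}\eta_i$ has its endpoint outside $R_\eps$. This is possible because $R_\eps$ is closed.

Start from $[-1,1]$. At stage $j$, remove from each remaining interval $I$ its central part of relative length $\eta_j$. On that part let $u$ be $u_j$, transported by the increasing affine map from $[-1,1]$ to $I$. Put $u=X$ on the remaining Cantor set $C$, which has positive measure. Let $\gamma$ be the Lipschitz curve with control $u$.

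Suppose that a $\CH$ curve $\Gamma$ agrees with $\gamma$ on a set $S\subset C$ of positive measure. Take a density point $t_0$ of $S$ with $\dot\gamma(t_0)=X$. Then $\dot\Gamma(t_0)=X$. Let $I$ be the interval of stage $j$ containing $t_0$. For large $j$ we have $|\dot\Gamma-X|\le\eps$ on $I$, and $S\cap I$ contains points $s<t$ on opposite sides of the central gap.

Consider the control on $I$ equal to $u$ on $[s,t]$ and to $X$ elsewhere. Rescaled to $[-1,1]$, it has its endpoint outside $R_\eps$, by the choice of the $\eta_i$. But replacing $u$ by $\dot\Gamma$ on $[s,t]$ does not change the endpoint, and this shows that it lies in $R_\eps$. Hence every $\CH$ curve differs from $\gamma$ almost everywhere on $C$.
\end{proof}

\section{Extension into the Heisenberg group}\label{s:6}

It remains to prove the following statement. By Theorem~\ref{t:general}, it says that for $k\le n$ every homogeneous homomorphism from $\R^k$ to $\He_n$ is pliable.

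\begin{theo}\label{t:heis}
If $k\le n$, then $(\R^k,\He_n)$ has the $\CH$ extension property.
\end{theo}

We shall build horizontal maps $M(\cdot,y)$ that approximate the data near $y$ and depend slowly on $y$. Lemma~\ref{l:freeze} merges them into one horizontal map, provided that they have no large fibers. Affine maps of low rank do have large fibers, so we add small oscillations. Their directions must be $\omega$-orthogonal to one another and to the prescribed derivative. The choice of these directions is the only place where $k\le n$ is used.

\subsection{Isotropic frames}

Let $W$ be a finite-dimensional real vector space with a possibly degenerate alternating form $\omega$. Its maximal isotropic subspaces all have the same dimension $\nu(W)$. A \emph{frame} is a linearly independent family of pairwise orthogonal vectors. If $S$ is spanned by a frame of $q$ vectors, then $\nu(S^\omega/S)=\nu(W)-q$.

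A labeling of the vertices of a simplicial complex by vectors of $W$ is \emph{admissible} if the labels of each simplex form a frame. Spheres and balls are combinatorial ones \cite{RS}, and the $(-1)$-sphere is empty. A subcomplex is \emph{full} if it contains every simplex whose vertices it contains.

\begin{lem}\label{l:frames}
Let $0\le j<\nu(W)$. An admissibly labeled $(j-1)$-sphere $\Sigma$ is the boundary of a $j$-ball in which it is full and to which the labeling extends admissibly. The number of vertices of the ball is bounded in terms of $j$ and of the number of vertices of $\Sigma$.
\end{lem}
\begin{proof}
We use induction on $j$. Choose $e\in W$, $e\ne0$, outside the span of the labels of each simplex of $\Sigma$. These spans have dimension at most $j<\dim W$. Call a nonempty simplex \emph{bad} if none of its labels is orthogonal to $e$. If there is no bad simplex, the cone over $\Sigma$ with apex labeled $e$ solves the problem. This covers $j=0$.

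Otherwise let $\sigma$ be a maximal bad simplex. Let $q$ be the number of its vertices and $S$ the span of its labels. Its link $\Lambda$ is a $(j-q-1)$-sphere. The labels of $\Lambda$ are orthogonal to $e$, by maximality, and they induce an admissible labeling in $S^\omega/S$. Since $j-q<\nu(S^\omega/S)$, induction gives a ball $B$ bounded by $\Lambda$. Lift the new labels to $S^\omega$, and add multiples of a label of $\sigma$ to make them orthogonal to $e$. The join $\sigma*B$ is then an admissibly labeled $j$-ball.

Replace $\sigma*\Lambda$ by $\partial\sigma*B$ in $\Sigma$. The new sphere $\Sigma'$ has one bad simplex fewer. The vector $e$ still lies outside the span of each simplex, because the labels of $\sigma*B$ are orthogonal to $S$ and $e$ is not. If $\Sigma'$ is full in a ball that it bounds, then gluing $\sigma*B$ along $\partial\sigma*B$ gives a ball bounded by $\Sigma$, in which $\Sigma$ is full. The number of these moves is at most the number of simplices of $\Sigma$, and the size of each is bounded by induction.
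\end{proof}

We need a version that is uniform and tolerates errors. A family $(e_i)$ in $\R^{2n}$ is \emph{$c$-independent} if $|\sum t_ie_i|\ge c|t|$ for all $t$. A \emph{$c$-labeling} is a labeling by unit vectors of $\R^{2n}$ that are $c$-independent on each simplex. Its \emph{defect} with respect to a linear map $a:\R^k\to\R^{2n}$ is the largest of the numbers $|a^*\omega|$, $|\omega(e_v,a\,\cdot)|$ for $v$ a vertex, and $|\omega(e_u,e_v)|$ for $uv$ an edge.

\begin{lem}\label{l:approx}
Given $j<n$, $N_0$ and $c>0$, there are $N_1$, $c'>0$ and a function $\Theta$ with $\Theta(0^+)=0$ such that the following holds for small $\vartheta>0$. Let $|a|\le1$, and let $\Sigma$ be a $(j-1)$-sphere with at most $N_0$ vertices and a $c$-labeling of defect at most $\vartheta$. Then this labeling extends to a $c'$-labeling of defect at most $\Theta(\vartheta)$ of a $j$-ball with at most $N_1$ vertices, bounded by $\Sigma$, in which $\Sigma$ is full.
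\end{lem}
\begin{proof}
Suppose first that the defect is zero. The space $W=(\operatorname{Im}a)^\omega$ has $\nu(W)=n$, so Lemma~\ref{l:frames} provides a ball. For each simplex $\sigma$ of the ball let $V_\sigma$ be the span of its labels, an isotropic subspace of $W$ of dimension $\dim\sigma+1$.

Subdivide the ball barycentrically relative to $\Sigma$. We label the barycenters of the simplices $\sigma\notin\Sigma$, interior vertices included, in order of increasing dimension. Each simplex of the subdivided boundary of $\sigma$ has at most $\dim\sigma$ vertices, so its labels span a proper subspace of $V_\sigma$. The number of these subspaces is bounded. Hence $V_\sigma$ contains a unit vector whose distance from all of them is bounded below in terms of $j$ and $N_0$. This is the label of the barycenter. The result is a $c''$-labeling of defect zero, with $c''=c''(j,N_0,c)$.

In general there are finitely many possible $\Sigma$, and the pairs formed by $a$ and a $c$-labeling make up a compact set. A pair of defect at most $\vartheta$ is therefore within $o(1)$ of a pair of defect zero as $\vartheta\to0$. Extend the latter, and then restore the original labels on $\Sigma$.
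\end{proof}

\subsection{Removing a parameter}

A map $m$ from a subset of $\R^k$ to $\R^{2n}$ is \emph{$\eta$-light} if every connected set $Z$ with $\diam m(Z)\le\eta$ has diameter less than $1$. A map into $\He_n$ is $\eta$-light if its projection is. Norms of maps into $\He_n$ are taken in the coordinates $\R^{2n}\times\R$.

\begin{lem}\label{l:freeze}
Given $q\ge2$, $\eta>0$ and $C_0$, there are $\kappa_0>0$ and $C_1$ with the following property. Let $m_0:B(0,3)\to\He_n$ be $\eta$-light, with $\|m_0\|_{\C^q}\le C_0$. Let $\mathcal D\subset B(0,3)\times B(0,10)$ be open, and suppose that each section $\{y\mid(x,y)\in\mathcal D\}$ is convex and contains $0$. Let $m\in\C^q(\mathcal D,\He_n)$ be horizontal in $x$, with $\|m(x,y)-m_0(x)\|_{\C^q}\le\kappa\le\kappa_0$. Then there is $m'\in\C^{q-1}(\mathcal D,\He_n)$, horizontal in $x$, such that:
\begin{enumerate}
\item[(a)] $\|m'-m_0\|_{\C^{q-1}}\le C_1\kappa$;
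\item[(b)] $m'(x,y)=m(x,0)$ if $|x|\le1$, and $m'(x,y)=m(x,y)$ if $|x|\ge2$;
\item[(c)] $m'(x,\cdot)=m(x,\cdot)$ whenever $m(x,\cdot)$ is constant.
\end{enumerate}
\end{lem}
\begin{proof}
We first construct a cutoff that is locally a function on the target. Take a smooth partition of unity $(\varphi_l)$ on $\R^{2n}$ with $\operatorname{supp}\varphi_l\subset B(w_l,\eta/8)$, with bounded overlap and with derivatives bounded in terms of $\eta$. The components of $(\pi m_0)^{-1}(B(w_l,\eta/2))$ are open and have diameter less than $1$. Let $\chi_l$ be the indicator function of the union of those that meet the closed unit ball. Put
$$h_x(w)=\sum_l\chi_l(x)\varphi_l(w)\qquad\text{for }|w-\pi m_0(x)|<\eta/8.$$
If $w\in\operatorname{supp}\varphi_l$ here, then $\pi m_0(x)\in B(w_l,\eta/4)$, so $\chi_l$ is constant near $x$. Thus $h_x(w)$ is locally independent of $x$. It takes values in $[0,1]$, equals $1$ for $|x|\le1$ and equals $0$ for $|x|\ge2$.

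Writing $h=h_x$, define $v_h$ by $\omega(v_h,\cdot)=dh$, and let $\Phi_x^t$ be the local flow on $\He_n$ of
$$\xi=\big(v_h,\;h+\tfrac12\omega(w,v_h)\big).$$
Since $\alpha(\xi)=h$ and $d\alpha=-\omega$, this flow preserves $\alpha$. It also preserves $h$, and it is locally independent of $x$.

Fix $y$, and write $m_s(x)=m(x,(1-s)y)$ and $\sigma(x,s)=\alpha(\partial_sm_s(x))$. The pull-back of $\alpha$ by $(x,s,t)\mapsto\Phi_x^t(m_s(x))$ is
\begin{equation}\label{e:pull}
\sigma\,ds+h_x(\pi m_s(x))\,dt .
\end{equation}
As $|\partial_sm_s|\le C\kappa$, for small $\kappa_0$ the equation $s=h_x(\pi m_s(x))$ has a unique solution $s=s(x,y)$ in $[0,1]$, by contraction. By the implicit function theorem its $\C^q$ norm is bounded. Evaluating $\sigma$ at this $s$ gives a function of $(x,y)$ with $\C^{q-1}$ norm at most $C\kappa$. Set
$$m'(x,y)=\Phi_x^{\sigma}(m_s(x))\cdot(0,-s\sigma).$$
By \eqref{e:pull}, the pull-back of $\alpha$ by $m'(\cdot,y)$ is $\sigma\,ds+s\,d\sigma-d(s\sigma)=0$.

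The bounds on $s$ and $\sigma$ give (a). If $|x|\le1$, then $s=1$ and $\Phi_x^\sigma$ is multiplication by $(0,\sigma)$. If $|x|\ge2$, then $s=0$ and $\Phi_x^\sigma$ is the identity. This gives (b). In case (c) we have $\sigma=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:heis}}

By Lemma~\ref{l:compact} we may take $K$ compact. We keep the notation of Section~\ref{s:2} and write $L(p)(x)=(a_px,0)$, with $|a_p|\le1$. The constants $c,C$ depend only on $k$ and $n$. The constants $C_\eps$ may also depend on $\eps\in(0,1]$, and they are nonincreasing in $\eps$.

Fix $N=N(k)$ with the following property. If $0<\mu\le\ell/100$ and $|\nabla\mu|\le1/100$ on $\Omega$, then $\Omega$ has a locally finite cover by balls $B(y_i,\mu(y_i))$ that split into $N$ classes, in each of which the tripled balls are disjoint. Such a cover is obtained as in Section~\ref{s:4}. Put $r=N+1$. All estimates on derivatives concern orders at most $r$.

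\medskip
\emph{Step 1: the classical extension.}
Decompose $\Omega$ into closed dyadic Whitney cubes $Q$ with $c\,\ell\le\diam Q\le\ell/100$ on $Q$. Let $(\varphi_Q)$ be the usual partition of unity, and let $p_Q\in K$ be nearest to $Q$. In the coordinates of $\He_n$ define
$$g=\sum_Q\varphi_QT_{p_Q},\qquad a=\sum_Q\varphi_Qa_{p_Q}.$$
Left translations are affine, so $T_p^{-1}\cdot g=\sum\varphi_Q\,T_p^{-1}\cdot T_{p_Q}$. Write $T_p(q)^{-1}\cdot f(q)=(u_0,\zeta_0)$ and $h=x-q$. Then $T_p(x)^{-1}\cdot T_q(x)$ equals
$$\Big(u_0+(a_q-a_p)h,\ \ \zeta_0+\tfrac12\omega\big(u_0,(a_p+a_q)h\big)-\tfrac12\omega\big(a_ph,(a_q-a_p)h\big)\Big).$$
The Whitney condition says that $u_0=o(|p-q|)$ and $\zeta_0=o(|p-q|^2)$. Let $y\in\Omega$, let $p\in K$ be nearest to $y$, and write $\ell=\ell(y)$. It follows that on $B(y,\ell/2)$ we have $g=T_p\cdot(u,\zeta)$ with
\begin{equation}\label{e:g}
|\partial^\gamma u|\le\beta(\ell)\ell^{1-|\gamma|},\qquad|\partial^\gamma\zeta|\le\beta(\ell)\ell^{2-|\gamma|},\qquad|a-a_p|\le\beta(\ell).
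\end{equation}
Fix also a smooth function $\tilde\ell$ on $\Omega$ with $c\,\ell\le\tilde\ell\le\ell/(20\sqrt k)$ and $|\partial^\gamma\tilde\ell|\le C\ell^{1-|\gamma|}$. We call $y+\tilde\ell(y)[-1,1]^k$ the \emph{window} of $y$.

\medskip
\emph{Step 2: a labeled triangulation.}
To $x\in\Omega$ associate the relatively open face containing $x$ of a smallest Whitney cube containing $x$. These faces form a cell decomposition of $\Omega$, with a bounded number of cells in each cube.

We triangulate and label the cells of dimension $j=0,\dots,k-1$ in turn. As $j\le k-1<n$, we may apply Lemma~\ref{l:approx} to the boundary of a $j$-cell, with the value of $a$ at its center. We identify the resulting ball with the cell by a piecewise linear homeomorphism extending the identification of the boundaries. By \eqref{e:g} the defects are bounded by a gauge at each stage, so the lemma applies when $\lambda$ is small. Finally we cone the boundary of each Whitney cube to its center, which gets no label. The homeomorphisms are chosen once for each configuration, so only finitely many triangulated cubes occur up to translation and homothety.

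From now on $u,v$ denote labeled vertices. Each $k$-simplex has exactly $k$ of them, and their labels $e_v$ are $c$-independent. Moreover
\begin{equation}\label{e:labels}
|\omega(e_u,e_v)|+|\omega(e_v,a(y)\,\cdot)|\le\beta(\ell(v))
\end{equation}
if $u,v$ are adjacent and $|y-v|\le\ell(v)/2$. The barycentric coordinate $\lambda_v$ is piecewise affine on $\Omega$, vanishes outside $B(v,\ell(v)/100)$ and satisfies $|\nabla\lambda_v|\le C/\ell(v)$.

\medskip
\emph{Step 3: oscillations without large fibers.}
Take a smooth $\chi\ge0$ supported in $(-1,1)$ with $\sum_{j\in\mathbb Z}\chi(\tau-j)=1$. For $\tau\in\R$ define $S_\tau:\R^k\to[-1,1]^k$ by
$$S_\tau(x)_i=\sum_{j\in\mathbb Z}\chi(\tau-j)\sin(2^jx_i).$$
Choose $c_1>0$ so that the labels of a simplex stay uniformly independent when each is moved by at most $c_1$. Consider the maps
\begin{equation}\label{e:model}
x\mapsto bx+\eps\sum_v\lambda_v\big(y+\tilde\ell(y)S_\tau(y+2^{-\tau}x)\big)^2e'_v,\qquad|x|\le3,
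\end{equation}
where $y\in\Omega$, $\tau\in\R$, $b$ is linear with $|b|\le1$, and $|e'_v-e_v|\le c_1$. We claim that they are all $3\eta(\eps)$-light, for a positive nondecreasing function $\eta$ depending only on $k$ and $n$.

Each component of $S(x)=S_\tau(y+2^{-\tau}x)$ is a convex combination of two sine waves in one variable $x_i$, with frequencies in $[1/2,2]$ and in ratio $2$. Up to translation and homothety, finitely many triangulations occur around a window. The remaining parameters, including the phases modulo $2\pi$, range in compact sets. So for $\eps\ge\eps_0$ the maps \eqref{e:model} lie in a uniformly compact family of maps of the same form. If the claim failed, a Hausdorff limit of connected sets would give a continuum of diameter at least $1$ in a fiber of one of these maps. It suffices therefore to show that their fibers are countable.

The window is covered by finitely many $k$-dimensional pieces on which the $\lambda_v$ are affine. On one piece, the coordinates of the $k$ labeled vertices form an invertible affine function $(A_1,\dots,A_k)$ of $S(x)$. The corresponding part of a fiber lies in a complex analytic set
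$$Z=\Big\{x\in\mathbb C^k\;\Big|\;bx+\eps\sum_{i=1}^kA_i(S(x))^2e'_i=w\Big\}.$$
The real vectors $e'_i$ remain independent in $\R^{2n}\otimes\mathbb C$. Hence $|S(x)|^2=O(1+|x|)$ on $Z$. Since $|S(x)|$ grows exponentially with $|\operatorname{Im}x|$, we get $|\operatorname{Im}x|=O(\log(2+|x|))$ on $Z$. Thus
$$\operatorname{Re}\sum x_i^2=|x|^2-2|\operatorname{Im}x|^2$$
tends to $+\infty$ at infinity in $Z$. On each irreducible component of $Z$ the modulus of $\exp(-\sum x_i^2)$ attains its maximum, so it is constant. The component is then compact, hence a point. This proves the claim.

We now smooth the functions $\lambda_v^2$. Let $\chi_1$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\psi_{v,\eps}$ be the mollification of $\lambda_v^2\chi_1(\lambda_v/\varrho)$ at scale $c\varrho\,\ell(v)$, where $\varrho=\varrho(\eps)$ is a small positive smooth function. Then
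\begin{equation}\label{e:psi}
\operatorname{supp}\psi_{v,\eps}\subset\{\lambda_v>0\},\qquad|\psi_{v,\eps}-\lambda_v^2|\le C\varrho,\qquad|\nabla\psi_{v,\eps}|\le C/\ell(v).
\end{equation}
The function $\psi_{v,\eps}(x)$ is jointly smooth in $(x,\eps)$, and its derivatives in the variables $(x/\ell(v),\eps)$ are bounded by $C_\eps$. We fix $\varrho(\eps)$ so small that the maps \eqref{e:model} are $\eta(\eps)$-light when $\lambda_v^2$ is replaced by $\psi_{v,\eps}$.

\medskip
\emph{Step 4: exact orthogonality.}
Call $u,v$ \emph{close} if $B(u,\ell(u)/2)$ meets $B(v,\ell(v)/2)$. Adjacent vertices are close, and each vertex is close to a bounded number of others. Color the vertices with a bounded number of colors, so that distinct vertices close to a common vertex have different colors.

The \emph{type} $\iota(v)$ consists of the color of $v$ and the set of colors of its adjacent vertices. Types range in a finite set $I$ depending only on $k$ and $n$. Two types are \emph{linked} if the color of each belongs to the set of the other. Two close vertices are then adjacent if and only if their types are linked.

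Let $V$ be the compact semialgebraic set of all $(b,(e_i)_{i\in I})$ such that $|b|\le1$, $|e_i|\le1$ and
$$b^*\omega=0,\qquad\omega(e_i,b\,\cdot)=0,\qquad\omega(e_i,e_{i'})=0\ \text{ for linked }i,i'.$$
Take smooth cutoffs $\chi_v$ with values in $[0,1]$, supported in $B(v,\ell(v)/2)$, equal to $1$ on $B(v,\ell(v)/4)$, and with $|\partial^\gamma\chi_v|\le C\ell(v)^{-|\gamma|}$. Put
$$W(y)=\Big(a(y),\Big(\sum_{\iota(v)=i}\chi_v(y)e_v\Big)_{i\in I}\Big).$$
Each sum has at most one nonzero term, and $|\partial^\gamma W|\le C\ell^{-|\gamma|}$. If $\lambda_v$ does not vanish identically on the window of $y$, then $\chi_v(y)=1$. By \eqref{e:g}, \eqref{e:labels} and compactness, $\dist(W(y),V)\le\beta(\ell(y))$.

We use two published results.
\begin{itemize}
\item A compact semialgebraic set is the image of a finite polyhedron under a homeomorphism that is the restriction of a $\C^r$ map \cite{Paw}.
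\item A continuous map from an open subset of a Euclidean space into a locally compact polyhedron can be approximated, in the strong $\C^0$ topology, by $\C^\infty$ maps with values in the polyhedron \cite{FG}.
\end{itemize}
By the first, there is a continuous retraction $R$ of an open neighborhood $\mathcal N$ onto $V$. By both, for every continuous $\theta:(0,2)\to(0,\infty)$ there is a $\C^r$ map
$$\Pi:\mathcal N\times(0,2)\to V\quad\text{with}\quad|\Pi(W,\eps)-R(W)|\le\theta(\eps).$$
For small $\lambda$, the values $W(y)$ lie in a fixed compact subset of $\mathcal N$, and
\begin{equation}\label{e:Pi}
|\Pi(W(y),\eps)-W(y)|\le\theta(\eps)+\beta(\ell(y)).
\end{equation}

\medskip
\emph{Step 5: a slowly varying family of horizontal maps.}
In Step~7 we shall choose $\theta$, a smooth function $t:(0,1]\to(0,t_0]$, and a smooth nondecreasing function $E:\R\to(0,1]$ with $E(-\infty)=0$. Here $t_0$ is a small constant. Put
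$$\eps(y)=E(\log\tilde\ell(y)),\qquad\mu(y)=t(\eps(y))\,\tilde\ell(y)=2^{-\tau(y)}.$$
The choices will satisfy two conditions:
\begin{enumerate}
\item[(A)] the derivatives of orders $1,\dots,r$ of $\log E$ and $\log(t\circ E)$ are bounded by $1$;
\item[(B)] $\theta(\eps(y))+\beta(\ell(y))\le c_1$ and $\beta(\ell(y))\le t(\eps(y))$.
\end{enumerate}
By (A), $|\partial^\gamma\log\eps|+|\partial^\gamma\tau|\le C\ell^{-|\gamma|}$ for $|\gamma|\ge1$. For small $t_0$ we thus have $\mu\le\ell/100$ and $|\nabla\mu|\le1/100$, and $\eps$ varies by a factor at most $2$ on $B(y,10\mu(y))$.

Write $\Pi(W(y),\eps(y))=(b(y),(e_i(y))_{i\in I})$. For $x\in\Omega$ and $|x-y|<5\mu(x)$ define
\begin{align*}
P(x,y)&=\sum_v\psi_{v,\eps(y)}\big(y+\tilde\ell(y)S_{\tau(y)}(x)\big)\,e_{\iota(v)}(y),\\
M(x,y)&=g(y)\cdot\big(b(y)(x-y)+\eps(y)\mu(y)P(x,y),\,0\big).
\end{align*}
Fix $y$. By \eqref{e:psi}, the vertices that contribute to $P$ near a given $x$ belong to one simplex. By the definition of $V$, their vectors $e_{\iota(v)}(y)$ and the image of $b(y)$ span an isotropic subspace. Hence $M$ is horizontal in $x$.

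For $y_0\in\Omega$ write $\mu_0,\eps_0,b_0$ for the values of $\mu,\eps,b$ at $y_0$. For any map $M'$ with the same domain as $M$, define its normalization
$$M'^{\,y_0}(x,y)=\delta_{1/\mu_0}\big(g(y_0)^{-1}\cdot M'(y_0+\mu_0x,\,y_0+\mu_0y)\big),\qquad|x|<3.$$
Its domain satisfies the hypotheses of Lemma~\ref{l:freeze}. Put
$$m_{y_0}(x)=M^{y_0}(x,0)=\big(b_0x+\eps_0P(y_0+\mu_0x,y_0),\,0\big).$$
By Step~3, \eqref{e:Pi} and (B), this map is $\eta(\eps_0)$-light. By \eqref{e:psi},
\begin{equation}\label{e:m}
\|m_{y_0}\|_{\C^r}\le C_{\eps_0},\qquad\|m_{y_0}(x)-(b_0x,0)\|_{\C^1}\le C\eps_0.
\end{equation}
These constants do not depend on $\theta$, $\Pi$, $t$ or $E$.

We claim that, with $\beta=\beta(\ell(y_0))$ and $t=t(\eps_0)$,
\begin{equation}\label{e:slow}
\|M^{y_0}-m_{y_0}\|_{\C^r}\le C_{\eps_0}\big(\theta(\eps_0)+\beta/t\big)+C'_{\eps_0}\,t,
\end{equation}
where $C'_\eps$ may depend on $\Pi$ but not on $t$ or $E$.

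Use \eqref{e:g} at $y_0$. Let $h=\mu_0y$, and let $(u_0,\zeta_0)$ and $(u_1,\zeta_1)$ be the values of $(u,\zeta)$ at $y_0$ and $y_0+h$. Then $g(y_0)^{-1}\cdot g(y_0+h)$ equals
$$\Big(a_ph+u_1-u_0,\ \ \zeta_1-\zeta_0+\tfrac12\omega(a_ph,u_0+u_1)-\tfrac12\omega(u_0,u_1-u_0)\Big).$$
As $\ell(y_0)/\mu_0\le C/t$, it follows that on $|y|<10$
\begin{equation}\label{e:G}
\big\|\delta_{1/\mu_0}\big(g(y_0)^{-1}\cdot g(y_0+\mu_0y)\big)-(a_py,0)\big\|_{\C^r}\le C\beta/t.
\end{equation}
By \eqref{e:g} and \eqref{e:Pi}, $|a_p-b_0|\le\theta(\eps_0)+2\beta$.

Apart from the term $x-y$, the second factor of $M$ depends on $y$ only through quantities that vary at scale $\ell$. These are $b$, $e_i$, $\eps$, $\mu/\mu_0$, $\tau$ and the position and size of the window. In the normalized variables, each $y$-derivative falling on them gains a factor $\mu_0/\ell(y_0)\le t$. Freezing them at $y_0$ therefore costs at most $C'_{\eps_0}t$ in $\C^r$. After freezing them and replacing the first factor by $(b_0y,0)$, we are left with
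$$(b_0y,0)\cdot\big(b_0(x-y)+\eps_0P(y_0+\mu_0x,y_0),\,0\big).$$
This equals $m_{y_0}(x)$, because $b_0y$ is $\omega$-orthogonal to the image of $b_0$ and to $P(\cdot,y_0)$. This proves \eqref{e:slow}.

\medskip
\emph{Step 6: merging the family.}
We show that there is a positive nondecreasing function $\kappa$, depending only on $k$ and $n$, with the following property. If
\begin{equation}\label{e:kappa}
\|M^y-m_y\|_{\C^r}\le\kappa(\eps(y))\quad\text{for all }y\in\Omega,
\end{equation}
then there is a horizontal $\C^1$ map $F:\Omega\to\He_n$ whose normalizations satisfy
\begin{equation}\label{e:F}
\|F^y-m_y\|_{\C^1}\le\eps(y)\quad\text{for all }y\in\Omega.
\end{equation}

Cover $\Omega$ by balls $B_i=B(y_i,\mu(y_i))$ in $N$ classes, as at the beginning of the proof. Put $M_0=M$. For $j=1,\dots,N$, obtain $M_j$ from $M_{j-1}$ by applying Lemma~\ref{l:freeze}, with $q=r-j+1\ge2$, to $M_{j-1}^{y_i}$ and $m_{y_i}$ for every ball of class $j$. The modifications take place over the disjoint balls $2B_i$. So $M_j$ is of class $\C^{r-j}$ and horizontal in $x$.

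Suppose that $B(y,3\mu(y))$ meets $3B_i$. By \eqref{e:G} and (B), the normalizations at $y$ and $y_i$ differ by affine changes of source and target that are bounded together with their inverses. Also $\eps(y)$ and $\eps(y_i)$ differ by a factor at most $2$. By induction on $j$, Lemma~\ref{l:freeze}(a) gives
$$\|M_j^y-M^y\|_{\C^{r-j}}\le C_{\eps(y)}\,\kappa(2^j\eps(y)),$$
as long as the smallness hypothesis of that lemma holds. The constants involve only the function $\eta$ and the bounds \eqref{e:m}. We can therefore choose $\kappa$ so small that the hypothesis holds at all $N$ stages and $\|M_N^y-m_y\|_{\C^1}\le\eps(y)$.

Every $x\in\Omega$ lies in some $B_i$. By Lemma~\ref{l:freeze}(b), $M_j(x,\cdot)$ is constant once that ball has been treated, and by (c) it stays constant. So $M_N(x,y)=F(x)$ is the required map.

\medskip
\emph{Step 7: choice of the parameters.}
The function $\kappa$ is now fixed. First choose $\theta\le c_1/2$ with $C_\eps\theta(\eps)\le\kappa(\eps)/3$, where $C_\eps$ is the constant in \eqref{e:slow}. This fixes $\Pi$ and $C'_\eps$. Next choose $t$ with $C'_\eps t(\eps)\le\kappa(\eps)/3$. Conditions (B) and \eqref{e:kappa} then hold as soon as
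$$\beta(\ell(y))\le\beta_*(\eps(y)),$$
for a positive nondecreasing function $\beta_*$ depending only on $k$ and $n$.

The gauge $\beta$ was determined in Steps 1--4, independently of $\theta$, $t$ and $E$. Choose $\lambda$ so small that the earlier requirements on it are met and $\sup\beta\le\beta_*(1)$. Finally construct $E$, starting from the value $1$ for large arguments and moving to the left. Let it pass from $2^{-j}$ to $2^{-j-1}$ only at scales where $\beta\le\beta_*(2^{-j-1})$, which is possible since $\beta(0^+)=0$. Make each passage over an interval so long that (A) holds.

Step~6 now provides $F$. Let $p\in K$ be nearest to $y\in\Omega$. By \eqref{e:F} and \eqref{e:m} at $x=0$, together with \eqref{e:g} and \eqref{e:Pi},
\begin{align*}
d(F(y),T_p(y))&\le C\big(\sqrt{\eps(y)}+\sqrt{\beta(\ell(y))}\big)\,\ell(y),\\
|DF_y-a_p|&\le C\eps(y)+\theta(\eps(y))+2\beta(\ell(y)).
\end{align*}
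As $\ell(y)\to0$ we have $\eps(y)\to0$. We may assume $\theta(\eps)\le\eps$ in the choice above, so $\theta(\eps(y))\to0$ as well. Lemma~\ref{l:field}(b) shows that $F$ extends the Whitney field. \qed

\medskip
Theorem~\ref{t:main} follows from Theorem~\ref{t:heis}, Proposition~\ref{p:lusin} and Example~\ref{e:sharp}.

\end{document}
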